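\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pr}{\mathfrak{p}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title[Rigid interfaces between coexisting phases]{Rigid interfaces between coexisting phases in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

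\begin{document}

\begin{abstract}
We prove a general existence theorem for rigid interfaces on $\Z^d$, $d\ge4$. It applies to every isotropic nearest-neighbor system with finitely many spin values, and allows hard constraints under a connectivity condition. Whenever the values of an order parameter on the pure phases fail to form an interval, there is a Gibbs measure containing an interface between phases on the two sides of a missing value. No assumption of low temperature or monotonicity is made. It follows that every first-order transition of such a system comes with infinitely many extremal Gibbs measures. For the $3$-state Potts antiferromagnet in high dimensions we obtain the interface state predicted by Feldheim and Spinka. We obtain its analogues for any number of states, for proper colorings and for the hard-core model.
\end{abstract}

\maketitle

\section{Introduction}

When a lattice system has several phases, can two of them occupy opposite halves of space within one Gibbs measure? This requires the interface between them to be \emph{rigid}, that is, to stay at a bounded height however large the system is. Dobrushin~\cite{Dob} proved in 1972 that this happens in the low-temperature Ising model when $d\ge3$. It never happens in the planar Ising model~\cite{Aiz,Hig}, and in three dimensions the interface is expected to become rough below the critical temperature. For $d\ge4$, Jiang and Lang~\cite{JL} have just shown that the Ising model has no such roughening transition.

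Much less is known for systems that order because of entropy. The standard example is the antiferromagnetic (AF) Potts model. Confirming a conjecture of Koteck\'y~\cite{Kot} in high dimensions, Feldheim and Spinka~\cite{FS} showed that its $3$-state version has six phases at low temperature. In each of them one color dominates one sublattice. They went on to conjecture~\cite[Section~1.3]{FS} that Dobrushin boundary conditions produce a Gibbs measure with a rigid interface between the phase in which color $0$ dominates the even sublattice and the phase in which color $1$ dominates the odd one. The usual tools do not apply here. The model has exponentially many ground states, lacks the monotonicity of the Ising model, and is not reflection positive across bonds.

We show that for $d\ge4$ the existence of rigid interfaces requires no such structure. It follows from a soft property of the set of phases. In particular, a Gibbs measure of the kind predicted in~\cite{FS} exists.

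\subsection{Main result}

A \emph{spin system} consists of a finite set $S$, activities $\lambda\colon S\to(0,\infty)$ and a non-zero symmetric matrix $W\colon S\times S\to[0,\infty)$. A configuration $\sigma$ on a finite set $\Lambda\subset\Z^d$ has weight
\[ \prod_{u\in\Lambda}\lambda(\sigma_u)\prod_{\{u,v\}\in E(\Lambda)}W(\sigma_u,\sigma_v). \]
A configuration is \emph{admissible} if $W(\sigma_u,\sigma_v)>0$ on all edges, and we consider only Gibbs measures supported on admissible configurations. The system is \emph{primitive} if some power of $W$ has positive entries. This holds when there are no hard constraints, and also for the hard-core model and for proper colorings with at least three colors.

The \emph{pressure} $\pr(\mu)$ of a periodic measure on admissible configurations is its entropy per site plus its mean log-weight per site. The maximal pressure is denoted by $P$, and the maximizers are the \emph{equilibrium states}. When $W>0$ these are exactly the periodic Gibbs measures. Let $\D_d$ be the group of \emph{even} vectors of $\Z^d$, those with even coordinate sum. A \emph{phase} is an equilibrium state that is invariant and ergodic under $\D_d$.

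Write vertices as $(x,z)\in\Z^{d-1}\times\Z$ and call $z$ the \emph{height}. The vertices of a given height form a \emph{layer}. A measure on admissible configurations is \emph{layered} if it is invariant under the horizontal even translations $\D_{d-1}\times\{0\}$.

An \emph{order parameter} is any function $\varphi\colon S\times S\to\R$. For a vertical edge $e$ with even endpoint $u$ and odd endpoint $v$, put $\varphi_e:=\varphi(\sigma_u,\sigma_v)$. The magnetization, the staggered magnetization and the energy of an edge are examples. For a layered measure $\nu$, let $m_\nu(z)$ be the average of $\nu(\varphi_e)$ over the edges $e$ joining layers $z$ and $z+1$. If $\mu$ is $\D_d$-invariant, this does not depend on $z$ and we write $m(\mu)$. Set
\[ \cM:=\{m(\mu):\mu\text{ is a phase}\}. \]

\begin{thm}\label{thm:gap}
Let $d\ge4$, and consider a primitive spin system and an order parameter. Suppose that $\inf\cM<t<\sup\cM$ and $t\notin\cM$. Then there is a layered Gibbs measure $\nu$ such that
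\[ \limsup_{z\to-\infty}m_\nu(z)<t<\liminf_{z\to+\infty}m_\nu(z). \]
In particular, $\nu$ is not invariant under any translation that changes heights.
\end{thm}

The next corollary needs no information about the phases other than their coexistence.

\begin{cor}\label{cor:infinite}
Let $d\ge4$. If two phases of a primitive spin system differ in the value of some order parameter, then the system has infinitely many extremal Gibbs measures.
\end{cor}

The hypothesis holds, for instance, at every point where $P$ is not differentiable in the activities and the positive entries of $W$, that is, at every first-order transition. Compare this with the planar Ising model, which has just two extremal Gibbs measures at low temperature.

When the phases are finite in number, we can identify what lies on the two sides of the interface. Let $T\nu$ denote the law of $\sigma(\cdot+2e_d)$ under $\nu$. A \emph{Dobrushin state} between two different phases $\mu$ and $\mu'$ is a layered Gibbs measure $\nu$ such that $T^k\nu$ converges weakly to one of them as $k\to-\infty$ and to the other as $k\to+\infty$.

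\begin{thm}\label{thm:finite}
Let $d\ge4$. Suppose that the equilibrium states of a primitive spin system are the convex combinations of $r\ge2$ extremal Gibbs measures $\mu_1,\dots,\mu_r$, which are $\D_d$-invariant and have distinct marginals on the vertical axis. Join $i$ to $j$ if there is a Dobrushin state between $\mu_i$ and $\mu_j$. Then the resulting graph on $\{1,\dots,r\}$ is connected.
\end{thm}

We do not claim that the graph is complete, since a third phase may wet the interface between two others.

\subsection{Gibbs states of the Potts antiferromagnet}\label{sec:potts}

The $q$-state AF Potts model at inverse temperature $\beta\in(0,\infty]$ has $S=\{0,\dots,q-1\}$, $\lambda\equiv1$ and $W(c,c')=\1_{c\ne c'}+e^{-\beta}\1_{c=c'}$. The case $\beta=\infty$ is that of proper $q$-colorings. Call $A\subset S$ \emph{balanced} if $|A|\in\{\lfloor q/2\rfloor,\lceil q/2\rceil\}$. A vertex \emph{follows} $A$ if it is even with color in $A$, or odd with color outside $A$.

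We use the following result of Peled and Spinka; see \cite[Theorems~1.1--1.3]{PS1} for $\beta=\infty$ and \cite[Sections~1.2 and~1.3.1]{PS2} for $\beta<\infty$. There is an absolute constant $C$ such that the following holds when
\begin{equation}\label{eq:range}
q\ge3,\qquad d\ge Cq^{12}\log^6q,\qquad Cq^2d^{-1/4}\log^{3/2}d\le\beta\le\infty .
\end{equation}
For each balanced $A$, the measures on growing domains whose boundary vertices follow $A$ converge to an extremal Gibbs measure $\mu_A$, which is a $\D_d$-invariant equilibrium state. Under $\mu_A$ each vertex follows $A$ with probability greater than $1/2$. Every equilibrium state is a convex combination of the $\mu_A$.

\begin{thm}\label{thm:potts}
Assume~\eqref{eq:range}. Let $A$ and $A'$ be balanced sets whose symmetric difference has size one if $q$ is odd, and size two if $q$ is even. Then there is a Dobrushin state between $\mu_A$ and $\mu_{A'}$.
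\end{thm}

For $q=3$, the sets $A=\{0\}$ and $A'=\{0,2\}$ give the even-$0$ and odd-$1$ phases of~\cite{FS}. In high dimensions, the range~\eqref{eq:range} contains the range $\beta\ge C\log d$ treated there.

The classification in~\cite{PS2} covers many other systems. A \emph{pattern} is a pair $(A,B)$ of subsets of $S$ such that $W$ equals its maximum on $A\times B$. It is \emph{dominant} if it maximizes $\lambda(A)\lambda(B)$, where $\lambda(A):=\sum_{s\in A}\lambda(s)$. Two patterns are \emph{equivalent} if they are related by a permutation of $S$ preserving $\lambda$ and $W$, possibly together with an exchange of $A$ and $B$.

\begin{cor}\label{cor:patterns}
Fix a primitive spin system with at least two dominant patterns, all equivalent. Then the conclusion of Theorem~\ref{thm:finite} holds for all large $d$, with one phase for each dominant pattern. In particular, for any fixed fugacity and all large $d$, the hard-core model has a Dobrushin state between its even and odd phases.
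\end{cor}

\subsection{Remarks and open problems}

\noindent{\bf Boundary conditions.} We build our measures from slabs with a vanishing external field. The conjecture in~\cite{FS} also asserts that the finite-volume measures with Dobrushin boundary conditions converge to an interface state. We do not prove this convergence, and our argument gives no bound on the width of the interface.

\smallskip
\noindent{\bf The dimension.} The theorems are false for $d=2$. They should also be false for $d=3$, because of roughening. The assumption $d\ge4$ enters only through Lemma~\ref{lem:cluster}, which needs three directions parallel to the interface. The dimension in Theorem~\ref{thm:potts} is large only because the classification of phases in~\cite{PS1,PS2} requires it.

\smallskip
\noindent{\bf The hypotheses.} Primitivity cannot simply be dropped: if $W$ is the identity matrix, all admissible configurations are constant. We do not know whether the assumption on the marginals in Theorem~\ref{thm:finite} is needed.

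\subsection{Discussion}

Most constructions of rigid interfaces follow one of two routes. The first is perturbative. It begins with~\cite{Dob} and was extended to systems within the scope of Pirogov--Sinai theory by Holick\'y, Koteck\'y and Zahradn\'ik~\cite{HKZ}, and to the random-cluster model by Gielis and Grimmett~\cite{GG}. The second uses ferromagnetic correlation inequalities, as in the work of van Beijeren~\cite{vB}. Widom--Rowlinson models were treated in~\cite{BLPO}. Shlosman and Vignaud~\cite{SV} used chessboard estimates to study interfaces in particular three-dimensional models with an order--disorder transition. Long-range order for proper $3$-colorings~\cite{Pel,GKRS} and for the AF Potts model~\cite{FS,PS1,PS2} was proved by contour and entropy methods. To our knowledge these have not been made to yield interface states.

The closest result is that of Jiang and Lang~\cite{JL}. They show for the Ising model, with $d\ge4$ and any $\beta>\beta_c$, that the limits obtained from Dobrushin boundary conditions are not translation invariant. Their theorem treats specific boundary conditions and is more precise than ours in that respect. Together with Bodineau's classification~\cite{Bod}, Theorem~\ref{thm:finite} gives another proof that non-translation-invariant Ising states exist in this range.

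Several of our ideas have precedents. Bricmont, Fontaine and Lebowitz~\cite{BFL} showed that surfaces of dimension at least three are rigid at all temperatures in certain effective models. The classical infrared bound~\cite{FSS} is unavailable in our setting. Our substitute adapts the combination of axial and diagonal spectral representations that Aizenman and Duminil-Copin~\cite{ADC} used to prove their sliding-scale infrared bound for ferromagnets. Forbidden values of an order parameter were exploited for a different purpose by Biskup and Koteck\'y~\cite{BK}. The folding in Lemma~\ref{lem:join} is familiar from the theory of hom-shifts~\cite{CM}. The embedded Ising model of Section~\ref{sec:apps} comes from~\cite{WSK,FeSo}.

\subsection{Proof outline}

Take a slab of height of order $H$. Apply a field of order $1/H$ that favors one phase in the upper half and another in the lower half. The field creates an interface and disappears in the limit $H\to\infty$. The danger is that the interface becomes diffuse, so that near its mean position one sees only a mixture of phases.

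\smallskip
\noindent{\bf Clustering.} A slab is a spin system on $\Z^{d-1}$ whose spins are columns. We prove that every spin system in dimension at least three has an equilibrium state in which averages over cubes of side $R$ have variance at most $C/R$, where $C$ depends only on the dimension. This bound survives the limit $H\to\infty$ and rules out mixtures.

Its proof needs reflection positivity in coordinate and diagonal hyperplanes at once, which no torus provides. We instead choose, among the equilibrium states, one that maximizes a suitable quadratic functional. Comparing pressures shows that the two-point function of this state is reflection positive in each direction.

\smallskip
\noindent{\bf The deficit.} To each interval of heights we attach a non-negative, superadditive quantity, which measures how far those layers are from equilibrium. Its total over the slab is bounded uniformly in $H$. Thus all but boundedly many layers are near equilibrium, and by clustering they are near a single phase. The field ensures that different phases occur. Centering at a place where the phase changes yields the desired measure.

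\subsection{Organization of the article}

Section~\ref{sec:prelim} collects standard facts. In Section~\ref{sec:main} we state three key lemmas and deduce Theorems~\ref{thm:gap} and~\ref{thm:finite} and Corollary~\ref{cor:infinite}. The lemmas on the deficit are proved in Section~\ref{sec:glue} and the clustering lemma in Section~\ref{sec:cluster}. Section~\ref{sec:apps} contains the proofs of Theorem~\ref{thm:potts} and Corollary~\ref{cor:patterns}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

A \emph{cube of side $R$} is a translate of $\{1,\dots,R\}^n$. We give spaces of probability measures the weak topology and fix a metric for it. The letter $C$ denotes constants that may change between occurrences.

A \emph{parity system} on $\Z^n$ is defined like a spin system, except that even and odd sites may have different activities. It need not be primitive. For such a system, \emph{periodic} means invariant under a finite-index subgroup of $\D_n$.

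\subsection{Pressure}

Fix a parity system on $\Z^n$. An \emph{interaction} is a periodic formal sum $V=\sum_{x,y}V_{xy}(\sigma_x,\sigma_y)$ with $\sup_x\sum_y\|V_{xy}\|_\infty<\infty$. Let $e_V(\mu)$ be its mean per site under a periodic measure $\mu$. Let $Z_\Lambda(V)$ be the partition function in $\Lambda$ with free boundary conditions, the weights being multiplied by $\exp(\sum_{x,y\in\Lambda}V_{xy})$. We use the following facts; see \cite[Chapters~3--4]{Rue} and \cite[Chapters~15--16]{Geo}.

\begin{enumerate}[\quad(P1)]
\item The functional $\pr$ is affine, and is upper semicontinuous on the measures invariant under a given lattice. Equilibrium states are Gibbs measures. Almost all ergodic components of an equilibrium state are equilibrium states.
\item Along van Hove sequences, $|\Lambda|^{-1}\log Z_\Lambda(V)\to P(V):=\max_\mu\{\pr(\mu)+e_V(\mu)\}$.
\item As $t\downarrow0$, we have $(P(tV)-P)/t\to\max\{e_V(\mu):\mu\text{ is an equilibrium state}\}$.
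\item The partition function of the torus $(\Z/L\Z)^n$, with $L$ even, is $\exp((P+o(1))L^n)$.
\end{enumerate}

We recall why (P4) holds in the presence of hard constraints. For the upper bound, delete the edges that wrap around. For the lower bound, note that the torus is a union of $2^n$ mirror images of $\{0,\dots,L/2\}^n$. Fix the most likely boundary values of this box and fill the images independently.

\subsection{Reflection positivity}

Let $\theta$ be an involution of a finite set $\Lambda^+\sqcup\Lambda^0\sqcup\Lambda^-$ that fixes $\Lambda^0$ pointwise and exchanges $\Lambda^+$ and $\Lambda^-$. Suppose that configurations have weights of the form
\begin{equation}\label{eq:RPform}
w\cdot\theta w\cdot\exp\Big(\sum_iF_i\cdot\theta F_i\Big),
\end{equation}
where $w\ge0$ and the $F_i$ are real functions of the spins in $\Lambda^+\cup\Lambda^0$. Then the measure is \emph{reflection positive}~\cite{FILS}, meaning that $\E[F\cdot\theta F]\ge0$ for every real function $F$ of these spins. To see this, condition on the spins in $\Lambda^0$ and expand the exponential. By Cauchy--Schwarz, events $E$ depending on these spins satisfy
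\begin{equation}\label{eq:double}
\Pr(E\cap\theta E)\ge\Pr(E)^2 .
\end{equation}

\subsection{Joining periodic layers}

The next lemma is our only use of primitivity.

\begin{lemma}\label{lem:join}
For every primitive spin system and every $n$, there is an even integer $N$ with the following property. Any two admissible $(2\Z)^n$-periodic configurations on $\Z^n$ are the bottom and top layers of an admissible, horizontally $(2\Z)^n$-periodic configuration on $\Z^n\times[-N,N]$.
\end{lemma}

\begin{proof}
Regard such a configuration $\omega$ as a function on the hypercube $(\Z/2\Z)^n$. For $1\le k\le n$, put
\[ \alpha_k(x):=(x_1+\dots+x_k+k-1,\,0,\dots,0,\,x_{k+1},\dots,x_n). \]
Each $\alpha_k$ maps edges of the hypercube to edges, $\alpha_1$ is the identity, and $\alpha_k(x)$ is adjacent to $\alpha_{k+1}(x)$. Hence $\omega\circ\alpha_1,\dots,\omega\circ\alpha_n$ can be stacked as consecutive layers. The last one depends only on the parity of $x$.

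Next, let $s_0,s_1,\dots$ satisfy $W(s_i,s_{i+1})>0$. The layers equal to $s_i$ at even $x$ and to $s_{i+1}$ at odd $x$ can be stacked in order. By primitivity, any two layers of this kind can be joined in any sufficiently large number of steps.
\end{proof}

\section{The slab and the proof of the main theorems}\label{sec:main}

\subsection{The key lemmas}

The constant in the first lemma does not depend on the system, and in particular not on the number of spin values.

\begin{lemma}[clustering]\label{lem:cluster}
For every $n\ge3$ there is a constant $C_0=C_0(n)$ such that every parity system on $\Z^n$ has a $\D_n$-invariant equilibrium state $\mu$ with the following property. If $f_x\in[0,1]$ is a fixed function of $\sigma_x$ and the parity of $x$, then
\begin{equation}\label{eq:cluster}
\Var_\mu\Big(\frac1{|B|}\sum_{x\in B}f_x\Big)\le\frac{C_0}{R}\qquad\text{for every cube $B$ of even side $R$.}
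\end{equation}
\end{lemma}

For the rest of this section and the next, fix a primitive spin system on $\Z^d$ with $d\ge4$, and put $n:=d-1$. A \emph{column observable} $\psi$ is a function of the parity of $x\in\Z^n$ and of finitely many spins in the column $\{x\}\times\Z$. We write $\psi_x$ for its value at $x$, and put $\bar\psi(\rho):=\frac12\rho(\psi_0+\psi_{e_1})$. A layered measure is \emph{clustering} if~\eqref{eq:cluster} holds for all $[0,1]$-valued column observables.

Let $\rho$ be a layered measure on $\Z^n\times I$, where $I$ is an interval, and let $X_z$ be the configuration in layer $z$. Write $h(X_i,\dots,X_j)$ for the joint entropy of these layers per site of $\Z^n$. Let $a(z)$ be the mean log-weight of the vertices and edges inside layer $z$, and $b(z)$ that of the edges between layers $z$ and $z+1$, both per site of $\Z^n$. For $i<j$, define the \emph{deficit}
\begin{align*}
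\Delta_\rho[i,j]:=(j-i)P&-\Big(h(X_i,\dots,X_j)-\tfrac12h(X_i)-\tfrac12h(X_j)\Big)\\
&-\sum_{z=i}^{j-1}\Big(\tfrac12a(z)+b(z)+\tfrac12a(z+1)\Big).
\end{align*}

\begin{lemma}\label{lem:deficit}
The deficit is non-negative and lower semicontinuous in $\rho$. It is also superadditive: $\Delta_\rho[i,k]\ge\Delta_\rho[i,j]+\Delta_\rho[j,k]$ for $i<j<k$.
\end{lemma}

Call a layered measure on $\Z^d$ \emph{flat} if it is clustering and all its deficits vanish. Let $\cK$ be the set of flat measures. It is compact by Lemma~\ref{lem:deficit}, and $T\cK=\cK$.

\begin{lemma}\label{lem:flat}
Let $\rho\in\cK$.
\begin{enumerate}[\quad(a)]
\item For any order parameter and any $z$, the closed interval with endpoints $m_\rho(z)$ and $m_\rho(z+1)$ is contained in $\cM$.
\item Under the assumptions of Theorem~\ref{thm:finite}, $\rho$ is one of $\mu_1,\dots,\mu_r$.
\end{enumerate}
\end{lemma}

We also record a consequence of the assumptions of Theorem~\ref{thm:finite}. Extremal Gibbs measures are tail trivial, so the marginals of the $\mu_i$ on the vertical axis are $T$-ergodic. Being distinct, they are mutually singular, and hence linearly independent. The same is then true of their marginals on a long enough segment. Therefore
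\begin{equation}\label{eq:separate}
\text{for each $i$ there is a column observable $\psi^i$ with }\bar\psi^i(\mu_j)=\1_{i=j}\text{ for all }j .
\end{equation}

\subsection{The slab}

Fix $\kappa\ge1$ and two column observables $\psi^+,\psi^-$ depending on the heights $0,\dots,l$. For large $H$, consider the spin system on $\Z^n\times[-2H,2H]$ with free top and bottom boundaries. Add to its log-weight the following field, for every $x\in\Z^n$:
\[ \frac\kappa H\sum_{0\le k\le H-l}\psi_x^+\big(\sigma(\cdot+2ke_d)\big)+\frac\kappa H\sum_{-H\le k<0}\psi_x^-\big(\sigma(\cdot+2ke_d)\big). \]
Under a layered measure $\rho$, the mean of the field per site of $\Z^n$ is $\kappa\,\cE_H(\rho)$, where
\[ \cE_H(\rho):=\frac1H\sum_{0\le k\le H-l}\bar\psi^+(T^k\rho)+\frac1H\sum_{-H\le k<0}\bar\psi^-(T^k\rho). \]

This is a parity system on $\Z^n$ whose spins are the admissible columns. Let $\nu_H$ be the equilibrium state given by Lemma~\ref{lem:cluster}. To regard it as a measure on $S^{\Z^d}$, we put a fixed spin at all sites outside the slab.

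A \emph{slab limit} is a subsequential limit of measures $T^{k_H}\nu_H$ with $H-|k_H|\to\infty$. Every slab limit is layered and clustering. It is also a Gibbs measure of the original system. Indeed, $\nu_H$ is a Gibbs measure of the slab by (P1), and the field changes the conditional law of a fixed finite set by a factor $1+O(\kappa/H)$.

\begin{lemma}\label{lem:energy}
There is a constant $C_1$, depending only on the spin system and $d$, with the following property. For any $\D_d$-invariant equilibrium states $\mu^+,\mu^-$ and all sufficiently large $H$,
\[ \kappa\,\cE_H(\nu_H)-\Delta_{\nu_H}[-2H,2H]\ge\kappa\big(\bar\psi^+(\mu^+)+\bar\psi^-(\mu^-)\big)-C_1 . \]
\end{lemma}

\begin{proof}
Here $C$ and $O(1)$ depend only on the spin system and $d$, and $o(1)$ refers to $H\to\infty$. Let $P_H$ be the maximal pressure of the slab, per site of $\Z^n$. It is attained by $\nu_H$, so the definition of the deficit gives
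\begin{equation}\label{eq:PH}
P_H=4HP-\Delta_{\nu_H}[-2H,2H]+\kappa\,\cE_H(\nu_H)+O(1).
\end{equation}

Take $N$ from Lemma~\ref{lem:join}. Let $P_H^+$ and $P_H^-$ be the maximal pressures of the half-slabs with heights in $[N,2H]$ and $[-2H,-N]$, each with the field terms it contains. We test these with the restrictions of $\mu^+$ and $\mu^-$. By subadditivity, the entropy of $2H-N$ consecutive layers is at least $2H-N$ times the entropy per site. Hence
\begin{equation}\label{eq:half}
P_H^\pm\ge(2H-N)P+\kappa\,\bar\psi^\pm(\mu^\pm)-C-o(1).
\end{equation}

Now place the upper half-slab over the torus $(\Z/L\Z)^n$ with $L=2^j$. The measure is reflection positive for the reflections $x_i\mapsto2s-x_i$, $s\in\Z$. Some configuration on $\{0,1\}^n\times\{N\}$ has probability at least $|S|^{-2^n}$. Apply~\eqref{eq:double} $j$ times in each direction, doubling the region each time. We find that layer $N$ equals the $(2\Z)^n$-periodic extension of this configuration with probability at least $|S|^{-2^nL^n}$. The same argument applies to layer $-N$ of the lower half-slab.

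Join the two periodic layers by Lemma~\ref{lem:join}. The inserted vertices and edges have weight at least $e^{-CL^n}$, and the field terms not yet counted contribute $o(1)L^n$ to the log-weight. By (P4), $P_H\ge P_H^++P_H^--C-o(1)$. Combining this with~\eqref{eq:PH} and~\eqref{eq:half} proves the lemma.
\end{proof}

Since $\cE_H$ is bounded and deficits are non-negative, we conclude that
\begin{gather}
\limsup_{H\to\infty}\Delta_{\nu_H}[-2H,2H]<\infty,\label{eq:bounded}\\
\liminf_{H\to\infty}\cE_H(\nu_H)\ge\bar\psi^+(\mu^+)+\bar\psi^-(\mu^-)-C_1/\kappa .\label{eq:forced}
\end{gather}

\begin{lemma}\label{lem:few}
For every open set $\cU\supset\cK$, the number of integers $k\in[-H,H]$ with $T^k\nu_H\notin\cU$ is bounded uniformly in $H$.
\end{lemma}

\begin{proof}
Suppose not. Then for every $j$ there are an $H$ and $j$ such integers $k$ for which the intervals $[2k-2j,2k+2j]$ are disjoint and lie inside the slab. By Lemma~\ref{lem:deficit} and~\eqref{eq:bounded}, one of these intervals has deficit $O(1/j)$, and so do all its subintervals. Let $\rho$ be a limit point, as $j\to\infty$, of the corresponding measures $T^k\nu_H$. It is a slab limit and lies outside $\cU$. By lower semicontinuity all its deficits vanish. Thus $\rho\in\cK$, a contradiction.
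\end{proof}

\begin{lemma}\label{lem:chain}
Suppose that $\cK$ is the disjoint union of compact $T$-invariant sets $\cK_1,\dots,\cK_r$. Then there is a finite sequence of labels $i_0,\dots,i_p$ with the following properties.
\begin{enumerate}[\quad(a)]
\item For each $1\le j\le p$ there is a slab limit $\nu$ such that $T^k\nu$ approaches $\cK_{i_{j-1}}$ as $k\to-\infty$ and approaches $\cK_{i_j}$ as $k\to+\infty$.
\item Put $\cK^*:=\cK_{i_0}\cup\dots\cup\cK_{i_p}$. For any $\D_d$-invariant equilibrium states $\mu^+,\mu^-$,
\[ \max_{\cK^*}\bar\psi^++\max_{\cK^*}\bar\psi^-\ge\bar\psi^+(\mu^+)+\bar\psi^-(\mu^-)-C_1/\kappa . \]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose open sets $\cU_i\supset\cK_i$ with disjoint closures, such that $T\cU_i\cap\cU_j=\emptyset$ for $i\ne j$. Call $k\in[-H,H]$ \emph{exceptional} if $|k|=H$ or if $T^k\nu_H$ lies in none of the $\cU_i$. Between two consecutive exceptional integers, all the measures $T^k\nu_H$ lie in the same $\cU_i$. We call $i$ the label of that gap.

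By Lemma~\ref{lem:few}, we may pass to a subsequence along which the number of exceptional integers is constant, and the length of each gap is either constant or tends to infinity. We may also assume that the diverging gaps have fixed labels $i_0,\dots,i_p$, listed from bottom to top.

For (a), let $k_H$ be the lower endpoint of the diverging gap with index $j$, and let $\nu$ be a limit point of $T^{k_H}\nu_H$. There are diverging gaps on both sides of $k_H$, so $\nu$ is a slab limit. We have $T^k\nu\in\overline{\cU_{i_j}}$ for all $k\ge1$, and $T^k\nu\in\overline{\cU_{i_{j-1}}}$ for all sufficiently negative $k$. By Lemma~\ref{lem:few}, every closed neighborhood of $\cK$ contains all but finitely many of the $T^k\nu$. This proves (a).

For (b), fix a neighborhood of $\cK^*$. Along our subsequence, Lemma~\ref{lem:few} shows that it contains $T^k\nu_H$ for all but boundedly many $k\in[-H,H]$. So the upper limit of $\cE_H(\nu_H)$ along the subsequence is at most the left side of (b). Now apply~\eqref{eq:forced}.
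\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Lemma~\ref{lem:flat}(a), each $\rho\in\cK$ satisfies either $m_\rho(z)>t$ for all $z$ or $m_\rho(z)<t$ for all $z$. This splits $\cK$ into two compact $T$-invariant sets $\cK_+$ and $\cK_-$.

Let $\mu^+$ and $\mu^-$ maximize and minimize $m$ over the $\D_d$-invariant equilibrium states. Call the two values $m_+$ and $m_-$. Then $m_-<t<m_+$, and $m_\rho(0)\in[m_-,m_+]$ for every $\rho\in\cK$. Let $\psi^+_x$ be $\varphi_e$ for the edge $e$ joining $(x,0)$ and $(x,1)$, so that $\bar\psi^+(\rho)=m_\rho(0)$. Put $\psi^-:=-\psi^+$, and choose $\kappa$ with $C_1/\kappa<\min\{m_+-t,\,t-m_-\}$.

Apply Lemma~\ref{lem:chain}. If all labels were $+$, part (b) would give $m_+-t\ge m_+-m_--C_1/\kappa$, which is false. Likewise they are not all $-$. Thus two consecutive labels differ. Part (a) gives a layered Gibbs measure whose translates approach $\cK_-$ at one end and $\cK_+$ at the other. After a reflection $z\mapsto-z$ if necessary, it satisfies the stated inequalities, by compactness of $\cK_\pm$.

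Finally, if $\nu$ were invariant under a translation that changes heights, then $m_\nu$ would be periodic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Suppose that there are finitely many extremal Gibbs measures. Translations permute them, so every Gibbs measure is periodic. Distinct phases are mutually singular Gibbs measures, so there are finitely many phases. Then $\cM$ is finite and has at least two points, and Theorem~\ref{thm:gap} yields a Gibbs measure that is not periodic. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Lemma~\ref{lem:flat}(b), we may apply Lemma~\ref{lem:chain} with $\cK_i:=\cK\cap\{\mu_i\}$. Given $i\ne j$, take $\psi^+:=\psi^i$ and $\psi^-:=\psi^j$ from~\eqref{eq:separate}, and take $\mu^+:=\mu_i$, $\mu^-:=\mu_j$ and $\kappa>C_1$. The right side of (b) exceeds $1$, so both $i$ and $j$ occur among the labels. By (a), consecutive labels are either equal or joined by a Dobrushin state.
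\end{proof}

\section{Gluing and the deficit}\label{sec:glue}

We prove Lemmas~\ref{lem:deficit} and~\ref{lem:flat} by assembling periodic measures from pieces of a layered one.

\begin{lemma}\label{lem:glue}
Let $\rho$ be a layered measure on $\Z^n\times I$, and let $z_0,z_1,\dots,z_N=z_0$ be heights in $I$ with $z_k\ne z_{k+1}$. Let $I_k$ be the interval with endpoints $z_k$ and $z_{k+1}$. Let $Y_k$ be the list of layers from $X_{z_k}$ to $X_{z_{k+1}}$, which may be descending. Put $L:=\sum_k|z_{k+1}-z_k|$. Then there is a layered measure $\tilde\rho$ on $\Z^d$, invariant under translation by $Le_d$, with the following properties.
\begin{enumerate}[\quad(a)]
\item Reading upward from height $z_0$, successive blocks of layers have the laws of $Y_0,\dots,Y_{N-1}$. Each block starts with the last layer of the previous one.
\item $L\,(P-\pr(\tilde\rho))=\sum_{k=0}^{N-1}\Delta_\rho(I_k)$.
\end{enumerate}
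\end{lemma}

Note that $L$ is even, and that each copy of a layer is placed at a height with the same parity as the original.

\begin{proof}
Extend the sequence $(z_k)$ periodically. Let the blocks form a two-sided Markov chain in which block $k$, given everything below it, has the conditional law of $Y_k$ given its first layer. This is consistent, because the last layer of $Y_k$ and the first layer of $Y_{k+1}$ have the same law. The resulting measure is layered and vertically $L$-periodic, and it satisfies (a).

For jointly $\D_n$-stationary fields $X,Y$ with finite alphabets, we have the standard formula
\[ h(X,Y)-h(X)=\lim_B|B|^{-1}\,\mathrm{Ent}(Y|_B\mid X), \]
where the conditioning is on the whole field $X$. Consequently, relative entropies per site add for fields that are conditionally independent given $X$. Adding block $k$ to the blocks below it therefore increases the entropy by $h(Y_k)-h(X_{z_k})$. Since $z_N=z_0$, the entropy of $\tilde\rho$ per vertical period and per site of $\Z^n$ is
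\[ \sum_k\big(h(Y_k)-h(X_{z_k})\big)=\sum_k\big(h(Y_k)-\tfrac12h(X_{z_k})-\tfrac12h(X_{z_{k+1}})\big). \]
The mean log-weight per period is the sum over the blocks, with each shared layer counted half in each of its two blocks. This gives (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:deficit}]
Lemma~\ref{lem:glue} with the heights $i,j,i$ gives $\Delta_\rho[i,j]=(j-i)(P-\pr(\tilde\rho))\ge0$. Superadditivity is the submodularity inequality
\[ h(X_i,\dots,X_k)+h(X_j)\le h(X_i,\dots,X_j)+h(X_j,\dots,X_k). \]
Finally, put $Y:=(X_i,\dots,X_j)$. By subadditivity, $h(Y)-h(X_i)$ is the infimum of $|B|^{-1}\mathrm{Ent}(Y|_B\mid X_i|_B)$ over cubes $B$ of even side. It is therefore upper semicontinuous in $\rho$, and so is $h(Y)-h(X_j)$. The terms $a(z)$ and $b(z)$ are continuous.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
(a) For $s\in[0,1]$, put $t_s:=(1-s)m_\rho(z)+s\,m_\rho(z+1)$. Suppose first that $s$ is rational. Apply Lemma~\ref{lem:glue} to the periodic sequence of round trips from $z+1$ whose $j$th trip visits $z+2$ if $\lfloor js\rfloor>\lfloor(j-1)s\rfloor$, and visits $z$ otherwise. Since $\rho$ is flat, $\tilde\rho$ is an equilibrium state.

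For a cube $B\subset\Z^d$ of even side $R$, let $\varphi_B$ be the average of $\varphi_e$ over the vertical edges with lower endpoint in $B$. Among any $J$ consecutive trips, the number that visit $z+2$ is within one of $sJ$. Hence $\tilde\rho(\varphi_B)=t_s+O(1/R)$. By clustering, the average within each pair of consecutive layers has variance $O(1/R)$. Therefore
\begin{equation}\label{eq:conc}
\tilde\rho\big((\varphi_B-t_s)^2\big)\le C/R\qquad\text{for every such }B,
\end{equation}
where $C$ does not depend on $s$.

Averaging $\tilde\rho$ over $\D_d$ gives a $\D_d$-invariant equilibrium state satisfying~\eqref{eq:conc}. By taking limits and using (P1), we obtain such a state for every real $s\in[0,1]$. By the mean ergodic theorem, almost all of its ergodic components have $m=t_s$. Thus $t_s\in\cM$.

(b) Lemma~\ref{lem:glue} with the heights $-j,j,-j$ gives an equilibrium state that agrees with $\rho$ on the layers in $[-j,j]$. Letting $j\to\infty$, we find that $\rho=\sum_iw_i\mu_i$ is a convex combination of the $\mu_i$. Under $\mu_k$, the average of $\psi^i$ over a cube of even side has mean $\1_{i=k}$, by~\eqref{eq:separate}. Its variance under $\rho$ is therefore at least $w_i(1-w_i)$. Since $\rho$ is clustering, $w_i\in\{0,1\}$.
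\end{proof}

\section{Clustering}\label{sec:cluster}

This section proves Lemma~\ref{lem:cluster}. Fix a parity system on $\Z^n$ with $n\ge3$. Let $\cF$ be the finite set of $\{0,1\}$-valued functions of a spin and a parity. It suffices to prove~\eqref{eq:cluster} for $f\in\cF$. Indeed, a general $f$ equals $\int_0^1\1_{f>s}\,ds$, and Minkowski's inequality applies.

\subsection{Choosing the equilibrium state}

Let $p_k$ be the $k$-step distribution of simple random walk on $\Z^n$, and put
\[ G_s:=\sum_{k\ge0}s^kp_k,\qquad J:=\sum_{j\ge1}2^{-j}G_{1/(j+1)} . \]
The function $J$ is positive, decays exponentially, and is invariant under signed permutations of the coordinates. For a periodic measure $\mu$ and $f\in\cF$, let $c^f_\mu(x)$ be the average of $\mu(f_yf_{y+x})$ over $y\in\Z^n$. Define
\[ Q(\mu):=\sum_{f\in\cF}\sum_xJ(x)\,c^f_\mu(x). \]
This functional is affine, and it is unchanged by even translations and by signed permutations. By (P1), it attains a maximum $Q_*$ on the equilibrium states, and the $\D_n$-invariant maximizers form a non-empty compact face of the set of $\D_n$-invariant measures. Let $\mu$ be an extreme point of this face. Then $\mu$ is $\D_n$-ergodic. We will show that it satisfies~\eqref{eq:cluster}.

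Let $\bar\mu$ be the average of the images of $\mu$ under signed permutations. It is again an equilibrium state with $Q(\bar\mu)=Q_*$. Fix $f\in\cF$ and put $c:=c^f_{\bar\mu}$.

We treat two reflections together:
\[ \begin{array}{lll}
\text{axial:}&\ell(x):=x_1,&b:=2e_1,\\[2pt]
\text{diagonal:}&\ell(x):=x_1-x_2,&b:=e_1-e_2 .
\end{array} \]
In both cases $\ell(b)=2$, the vector $b$ is even, and $\theta x:=x-\ell(x)b$ is a parity-preserving reflection. The \emph{level} $\ell$ changes by at most one along an edge. Put $\Pi:=\{\ell=0\}$ and $U:=\{\ell\ge1\}$. Write $\tau_ug:=g(\cdot-u)$.

\subsection{Dominated functions}

Call a real function $g\in\ell^1(\Pi\cup U)$ \emph{dominated} if there is an $\varepsilon>0$ such that
\begin{equation}\label{eq:dom}
\varepsilon\sum_{u\in\Pi}\Big(\sum_{x\in U}a(x)g(x-u)\Big)^2\le\sum_{x,y\in U}a(x)a(y)J(x-\theta y)
\end{equation}
for all finitely supported $a\colon U\to\R$. Let $\cD$ be the $\ell^1$-closure of the set of dominated functions. Let $\sL$ be the identity in the axial case, and $\sL:=1+\tau_{e_1+e_2}$ in the diagonal case.

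\begin{lemma}\label{lem:dense}
The kernel $J(x-\theta y)$ is positive semidefinite on $U$. Moreover, for every $k\ge0$ there is an $N_k$ such that $\sL^{N_k}g\in\cD$ for every finitely supported $g$ on $\{0\le\ell\le k\}$.
\end{lemma}

\begin{proof}
A walk from $x\in U$ to $\theta y$, with $y\in U$, must visit $\Pi$. Splitting it at the first and last visits gives
\[ G_s(x-\theta y)=\sum_{u,u'\in\Pi}\chi(x,u)\,G_s(u-u')\,\chi(y,u'), \]
where $\chi(x,u)$ is the total weight of the walks from $x$ that first hit $\Pi$ at $u$. Since $G_s$ has a positive Fourier transform, the form
\[ B_s(a,a'):=\sum_{x,y\in U}a(x)a'(y)G_s(x-\theta y) \]
is positive semidefinite. This proves the first claim.

It follows that the dominated functions form a linear space, which is invariant under translations by $\Pi$ and contains the summable functions supported on $\Pi$. The same is true of $\cD$.

Fix $y\in U$ and $s=1/(j+1)$. The Gram matrix $B_s(\delta_{y+u},\delta_{y+u'})$, indexed by $u,u'\in\Pi$, has row sums at most $\|G_s\|_1\le2$. So its operator norm is at most $2$, and Bessel's inequality gives
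\[ \sum_{u\in\Pi}B_s(a,\delta_{y+u})^2\le2B_s(a,a). \]
Hence the restriction of $G_s(\cdot-\theta y)$ to $U$ is dominated. Now $s^{-k}(G_s-\sum_{i<k}s^ip_i)\to p_k$ in $\ell^1$ as $s\to0$. By induction on $k$, the restriction of each $p_k(\cdot-\theta y)$ to $U$ belongs to $\cD$.

Take $\ell(y)=1$ and $k\ge1$. The function $p_{k+1}(\cdot-\theta y)$ vanishes above level $k$, and at level $k$ it counts walks all of whose steps raise the level. The only such step is $e_1$ in the axial case. In the diagonal case there are two, $e_1$ and $-e_2$, which differ by $e_1+e_2$. So the part at level $k$ is a positive multiple of $\sL^{k+1}\delta_x$ for some $x$, and every $x$ at level $k$ arises from some $y$. Thus $\sL^{k+1}\delta_x$ differs from an element of $\cD$ by a finitely supported function on the lower levels. The second claim follows by induction, with $N_0:=0$ and $N_k:=N_{k-1}+k+1$.
\end{proof}

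\subsection{Reflection positivity of the maximizer}

\begin{lemma}\label{lem:RP}
Every $g\in\cD$ satisfies $\sum_{x,y}g(x)g(y)\,c(x-\theta y)\ge0$.
\end{lemma}

\begin{proof}
Since $|c|\le1$, we may assume that $g$ satisfies~\eqref{eq:dom} for some $\varepsilon>0$. Constants in this proof may depend on the system and on $g$. Let $K$ be a large even integer and put $\Pi_j:=\{\ell=jK\}$. The union $\Gamma$ of these hyperplanes is the lattice $\Pi\oplus\Z\frac K2b$, which has index $K$ in $\Z^n$.

\smallskip
\noindent{\bf Two interactions.}
Set $J_K(x,y):=0$ if some $\Pi_j$ strictly separates $x$ from $y$ and at least one of $|\ell(x)-jK|$, $|\ell(y)-jK|$ is at least $K$. Otherwise set $J_K(x,y):=J(x-y)$. Define
\[ V:=\sum_{f'\in\cF}\sum_{x,y}J_K(x,y)f'_xf'_y . \]
Only pairs whose levels differ by more than $K$ have been discarded. Hence every periodic measure $\mu'$ satisfies
\begin{equation}\label{eq:trunc}
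|e_V(\mu')-Q(\mu')|\le\delta_K,\qquad\text{where }K\delta_K\to0\text{ as }K\to\infty .
\end{equation}

Next put $g_K:=g\1_{\ell<K}$, and for $w\in\Gamma$ define
\[ F_w:=\sum_xg_K(x)f_{w+x},\qquad F'_w:=\sum_xg_K(x)f_{w+\theta x},\qquad V':=\sum_{w\in\Gamma}F_wF'_w . \]
If $w\in\Pi_j$, then $F'_w$ is the mirror image of $F_w$ in $\Pi_j$. Half of the points of $\Gamma$ are even, because $e_3\in\Pi$. Therefore
\begin{equation}\label{eq:eV}
e_{V'}(\bar\mu)=\frac1K\sum_{x,y}g_K(x)g_K(y)\,c(x-\theta y).
\end{equation}
Both $V$ and $V'$ are invariant under $\theta$ and under $\Gamma\cap\D_n$. Both couple only sites whose levels differ by less than $2K$.

\smallskip
\noindent{\bf Comparing pressures.}
We claim that
\begin{equation}\label{eq:compare}
P\big(t(V-2\varepsilon V')\big)\le P(tV)\qquad\text{for all }t>0 .
\end{equation}
For $L\ge4$, consider the tube $\{x:|x-\frac12\ell(x)b|_\infty\le L\}$ modulo translation by $LKb$. This is a finite cylinder in which levels are defined modulo $2LK$. Put the spin system on it with free lateral boundary, and add the interaction $t(V-2\eta V')$, where $0\le\eta\le\varepsilon$. Here $f_x$ and $f'_x$ are taken to be zero outside the tube. Let $Z_L(\eta)$ be the partition function.

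On the cylinder, $\theta$ fixes $\Pi_0$ and $\Pi_L$ pointwise and exchanges the two open halves between them. No edge joins these open halves. The interaction terms that join them across $\Pi_0$ are
\[ 2t\sum_{x,y}\Big(\sum_{f'\in\cF}J(x-\theta y)f'_xf'_{\theta y}-\eta\sum_{u\in\Pi}g(x-u)g(y-u)f_xf_{\theta y}\Big), \]
where $x$ and $y$ range over the sites of the tube with levels in $[1,K-1]$. By Lemma~\ref{lem:dense} and~\eqref{eq:dom}, the kernel multiplying $f'_xf'_{\theta y}$ is positive semidefinite for every $f'$, including $f'=f$. The terms that cross $\Pi_L$ have the same form. So the weight is of the form~\eqref{eq:RPform}, and the measure is reflection positive in $\Pi_0$.

By invariance under the even vector $\frac K2b$, the measure is reflection positive in every $\Pi_j$. Thus $\E[F_wF'_w]\ge0$ for all $w\in\Gamma$. Differentiating in $\eta$, we obtain $Z_L(\varepsilon)\le Z_L(0)$.

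It remains to identify the growth rate of $Z_L(\eta)$. Let $\Lambda$ be the part of the tube with $0\le\ell\le LK$. Let $Z_\Lambda^\zeta$ be its partition function with the configuration on the two end faces fixed to $\zeta$. Dropping the crossing terms and using the symmetry $\theta$, we get
\[ Z_L(\eta)=e^{O(L^{n-1})}\sum_\zeta(Z_\Lambda^\zeta)^2=e^{O(L^{n-1})}\Big(\sum_\zeta Z_\Lambda^\zeta\Big)^2, \]
since there are $e^{O(L^{n-1})}$ choices of $\zeta$. By (P2), the growth rate per site is $P(t(V-2\eta V'))$. This proves~\eqref{eq:compare}.

\smallskip
\noindent{\bf Conclusion.}
By (P2), the left side of~\eqref{eq:compare} is at least $P+t(e_V(\bar\mu)-2\varepsilon e_{V'}(\bar\mu))$. By (P3) and~\eqref{eq:trunc}, the right side is at most $P+t(Q_*+\delta_K)+o(t)$ as $t\downarrow0$. Since $e_V(\bar\mu)\ge Q_*-\delta_K$, it follows that $e_{V'}(\bar\mu)\ge-\delta_K/\varepsilon$. Multiply by $K$, use~\eqref{eq:eV}, and let $K\to\infty$.
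\end{proof}

\subsection{The spectral measure}

The function $c$ is positive definite, so $c(x)=\int e^{i\xi\cdot x}\,d\Sigma(\xi)$ for a measure $\Sigma$ on $(\R/2\pi\Z)^n$. This measure has mass at most one and is invariant under signed permutations. Write $\|u\|:=\dist(u,2\pi\Z)$ and $|\xi|:=\max_i\|\xi_i\|$. Put
\[ \xi_\perp:=\begin{cases}(\xi_2,\dots,\xi_n)&\text{in the axial case},\\(\xi_1+\xi_2,\xi_3,\dots,\xi_n)&\text{in the diagonal case}.\end{cases} \]
For $\gamma\in[0,1]$, let $\sP_\gamma$ be the Poisson kernel, that is, the probability measure on $\R/2\pi\Z$ with Fourier coefficients $\gamma^{|k|}$.

\begin{lemma}\label{lem:poisson}
Let $E$ be a Borel set determined by $\xi_\perp$. In the diagonal case, assume that $\xi_1+\xi_2\ne\pi$ on $E$. Then the image of $\Sigma|_E$ under $\xi\mapsto\xi\cdot b$ equals $\int\sP_\gamma\,d\varrho(\gamma)$ for some positive measure $\varrho$ on $[0,1]$.
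\end{lemma}

\begin{proof}
The kernel $c(x-\theta y)$ is real and symmetric, so Lemma~\ref{lem:RP} extends to the complex span of $\cD$ as a Hermitian inequality. Take $j\in\{0,1\}$, complex numbers $a_0,\dots,a_M$ and a finitely supported function $g_0$ on $\Pi$. With $N:=N_{2M+1}$, Lemma~\ref{lem:dense} allows us to apply the inequality to
\[ g:=\sL^N\sum_ka_k\,\tau_{je_1+kb}\,g_0 . \]
For $u,u'\in\Pi$ we have $(je_1+kb+u)-\theta(je_1+k'b+u')=(j+k+k')b+u-u'$. The inequality therefore reads
\[ \sum_{k,k'}a_k\overline{a_{k'}}\int e^{i(j+k+k')\xi\cdot b}\,|\hat g_0|^2\,|\hat\sL|^{2N}\,d\Sigma\ge0 . \]
Here $\hat g_0$ is an arbitrary trigonometric polynomial in $\xi_\perp$. The multiplier $\hat\sL$ equals $1$ or $1+e^{i(\xi_1+\xi_2)}$, and does not vanish on $E$. Approximating $\1_E|\hat\sL|^{-N}$ by such polynomials in $L^2(|\hat\sL|^{2N}\Sigma)$, we may replace $|\hat g_0|^2|\hat\sL|^{2N}$ by $\1_E$.

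Put $s_k:=\int_Ee^{ik\xi\cdot b}\,d\Sigma$. The reflection $\theta$ preserves $\Sigma$ and $\xi_\perp$ and reverses $\xi\cdot b$, so $s_k=s_{-k}$ is real. We have shown that the Hankel matrices $(s_{k+k'})$ and $(s_{k+k'+1})$, $k,k'\ge0$, are positive semidefinite. By Stieltjes' theorem, $s_k=\int\gamma^k\,d\varrho(\gamma)$ for $k\ge0$ and some positive measure $\varrho$ on $[0,\infty)$. Since $(s_k)$ is bounded, $\varrho$ is supported on $[0,1]$.
\end{proof}

\begin{lemma}\label{lem:small}
For every $r>0$, we have $\Sigma(0<|\xi|\le r)\le Cr$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
We may assume that $r\le1/10$. The measure $\sP_1$ is the point mass at $0$. For $\gamma<1$, the density of $\sP_\gamma$ is
\[ \frac1{2\pi}\cdot\frac{1-\gamma^2}{(1-\gamma)^2+2\gamma(1-\cos u)} . \]
It is non-increasing in $\|u\|$, and hence at most $1/(2\|u\|)$. Its product with $1-\cos u$ is non-decreasing in $\|u\|$. Thus, for every $\gamma\in[0,1]$,
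\begin{align}
\sP_\gamma\big(I\cap\{\|u\|\ge\tfrac1{10}\}\big)&\le5|I|\qquad\text{for every arc }I,\label{eq:P1}\\
\sP_\gamma(r<\|u\|\le2r)&\le(C/r)\,\sP_\gamma(1\le\|u\|\le2).\label{eq:P2}
\end{align}

We first use the diagonal reflections. Let $i\ne j$, and let $E$ be a Borel set determined by $\xi_i+\xi_j$ and $(\xi_k)_{k\ne i,j}$. We claim that
\begin{equation}\label{eq:diag}
\Sigma\big(E\cap\{\dist(\xi_i,\pi\Z)\ge\tfrac15,\ \|\xi_j\|\le r\}\big)\le25\,r\,\Sigma(E).
\end{equation}
On the set in question, both $s:=\xi_i+\xi_j$ and $u:=\xi_i-\xi_j$ are at distance at least $1/10$ from $\pi\Z$. Partition the possible values of $s$ into arcs of length at most $r$. When $s$ lies in one of them, $u=s-2\xi_j$ lies in a fixed arc of length at most $5r$. Apply Lemma~\ref{lem:poisson} and~\eqref{eq:P1} to the part of $E$ over each arc, and sum. This gives~\eqref{eq:diag}.

Now consider the sets
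\begin{align*}
E_1&:=\{r/2<\|\xi_1\|\le r,\ \|\xi_2\|\le r,\ \|\xi_3\|\le r\},\\
E_2&:=\{\dist(\xi_1,\pi\Z)\ge\tfrac12,\ \|\xi_2\|\le r,\ \|\xi_3\|\le r\},\\
E_3&:=\{\dist(\xi_1+\xi_2,\pi\Z)\ge\tfrac25,\ \|\xi_3\|\le r\}.
\end{align*}
The axial case of Lemma~\ref{lem:poisson}, with $E=\{\|\xi_2\|\le r,\|\xi_3\|\le r\}$ and $u=2\xi_1$, together with~\eqref{eq:P2}, gives $\Sigma(E_1)\le(C/r)\Sigma(E_2)$. Since $E_2\subset E_3$, inequality~\eqref{eq:diag} with $(i,j)=(1,2)$ gives $\Sigma(E_2)\le Cr\,\Sigma(E_3)$. On $E_3$, one of $\xi_1,\xi_2$ is at distance at least $1/5$ from $\pi\Z$. So~\eqref{eq:diag}, with $(i,j)=(1,3)$ and $(2,3)$ and with $E$ the whole torus, gives $\Sigma(E_3)\le Cr$.

Altogether, $\Sigma(E_1)\le Cr$. By symmetry, $\Sigma(r/2<|\xi|\le r)\le Cnr$. The lemma follows by summing over dyadic scales.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
Let $B$ be a cube of even side $R$ and put $f_B:=|B|^{-1}\sum_{x\in B}f_x$. The mean $\bar f:=\mu(f_B)$ does not depend on $B$. Let $D_R(\xi):=|B|^{-1}\sum_{x\in B}e^{i\xi\cdot x}$. The set of differences of points of a cube, counted with multiplicity, is invariant under signed permutations. Therefore
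\[ \tfrac12\big(\mu(f_B^2)+\mu(f_{B+e_1}^2)\big)=\frac1{|B|^2}\sum_{x,y\in B}c^f_\mu(x-y)=\frac1{|B|^2}\sum_{x,y\in B}c(x-y)=\int|D_R|^2\,d\Sigma . \]
Letting $R\to\infty$ and using the ergodicity of $\mu$, we find that $\Sigma(\{0\})=\bar f^{\,2}$. Since $|D_R(\xi)|\le\min\{1,\pi/(R|\xi|)\}$, Lemma~\ref{lem:small} and a dyadic decomposition give
\[ \Var_\mu(f_B)\le2\int_{\xi\ne0}|D_R|^2\,d\Sigma\le\frac{C_0(n)}R . \qedhere \]
\end{proof}

\section{The Potts antiferromagnet and dominant patterns}\label{sec:apps}

\subsection{Proof of Theorem~\ref{thm:potts}}

Theorem~\ref{thm:finite} alone would give a chain of interfaces leading from $\mu_A$ to $\mu_{A'}$. We choose the field so that no other phase can appear in the chain.

Let $(-1)^u$ denote the parity sign of a vertex $u$. For a color $c$, put $\chi_c(u):=(-1)^u\1_{\sigma_u=c}$. Let $M_c(\rho)$ be the mean $\bar\psi(\rho)$ of the column observable $\chi_c(x,0)+\chi_c(x,1)$. For a $\D_d$-invariant measure $\mu$, this equals $\mu(\sigma_0=c)-\mu(\sigma_{e_1}=c)$.

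Permutations of the colors act on the measures $\mu_B$ in the natural way, and an odd translation exchanges $\mu_B$ and $\mu_{S\setminus B}$. By the facts quoted in Section~\ref{sec:potts}, there is thus an $\alpha>0$ such that, for every balanced $B$,
\begin{equation}\label{eq:signs}
M_c(\mu_B)=\begin{cases}\alpha/|B|&\text{if }c\in B,\\-\alpha/(q-|B|)&\text{if }c\notin B.\end{cases}
\end{equation}
In particular the $\mu_B$ have distinct marginals on the vertical axis, and the assumptions of Theorem~\ref{thm:finite} hold.

Partition the colors into $S_1:=A\cap A'$, $S_2:=A\triangle A'$ and $S_3:=S\setminus(A\cup A')$. For $\varepsilon>0$, put
\[ h^+:=\1_A+\varepsilon(\1_{S_1}-\1_{S_3}),\qquad h^-:=\1_{A'}+\varepsilon(\1_{S_1}-\1_{S_3}), \]
and define $\psi_x^\pm:=\sum_ch^\pm_c\,(\chi_c(x,0)+\chi_c(x,1))$.

By~\eqref{eq:signs}, we have $\sum_{c\in A}M_c(\mu_B)\le\alpha$, with equality only if $B=A$. So for small $\varepsilon$, the measure $\mu_A$ is the only phase maximizing $\bar\psi^+$, and $\mu_{A'}$ is the only phase maximizing $\bar\psi^-$. Take $\kappa$ large and apply Lemma~\ref{lem:chain}, with $\mu^+=\mu_A$ and $\mu^-=\mu_{A'}$. By part (b), both $A$ and $A'$ occur as labels.

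\smallskip
We claim that for $(c,c')\in(S_1\times S_2)\cup(S_2\times S_3)$ and $-H\le k<H$,
\begin{equation}\label{eq:order}
M_c(T^k\nu_H)\ge M_{c'}(T^k\nu_H).
\end{equation}
For such a pair, $h_c^\pm>h_{c'}^\pm$. Consider a finite piece of the slab. Fix the set $Y$ of vertices colored $c$ or $c'$, and fix the colors outside $Y$. On $Y$, put $s_u:=\chi_c(u)-\chi_{c'}(u)\in\{\pm1\}$. Two neighbors in $Y$ have the same color exactly when $s_u\ne s_v$. Up to a constant factor, the weight is therefore that of a ferromagnetic Ising model on $Y$. Its external field is $\frac\kappa{2H}(h_c^\pm-h_{c'}^\pm)>0$, except in the top layer, where it is zero.

Subtract $\eta(\chi_c(u)-\chi_{c'}(u))$ from the log-weight for every $u$ in layers $2k$ and $2k+1$. For small $\eta>0$, this lowers the Ising field while keeping it non-negative. By the first Griffiths inequality, the Ising partition function does not increase. This remains true at $\beta=\infty$, by taking a limit. Summing over $Y$ and the other colors, we see that the maximal pressure of the slab does not increase. On the other hand, testing with $\nu_H$ shows that the new maximal pressure is at least $P_H-\eta\,(M_c-M_{c'})(T^k\nu_H)$. This proves~\eqref{eq:order}.

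\smallskip
The inequalities~\eqref{eq:order} pass to slab limits and to the limits of their translates. By Lemma~\ref{lem:chain}(a), they hold for $\mu_B$ whenever $B$ is a label. In view of~\eqref{eq:signs}, this means two things. If $B$ meets $S_2$, then it contains $S_1$. If $B$ meets $S_3$, then it contains $S_2$. Hence
\[ B\subset S_1,\qquad\text{or}\qquad S_1\subset B\subset S_1\cup S_2,\qquad\text{or}\qquad B\supset S_1\cup S_2 . \]
For odd $q$, we have $|S_1|=\lfloor q/2\rfloor$ and $|S_2|=1$. For even $q$, we have $|S_1|=q/2-1$ and $|S_2|=2$. In both cases the only balanced sets of the above form are $A$ and $A'$. So these are the only labels, and they appear consecutively somewhere. Lemma~\ref{lem:chain}(a) gives a Dobrushin state between $\mu_A$ and $\mu_{A'}$. \qed

\subsection{Proof of Corollary~\ref{cor:patterns}}

By \cite[Theorems~1.1--1.3]{PS2}, for large $d$ the equilibrium states are the convex combinations of extremal, $\D_d$-invariant Gibbs measures $\mu_{(A,B)}$, one for each dominant pattern. Under $\mu_{(A,B)}$, an even spin lies in $A$ and an odd spin lies in $B$ with probability $1-o(1)$ as $d\to\infty$. It remains to check that these measures have distinct marginals on the vertical axis.

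Suppose that $\mu_{(A,B)}$ and $\mu_{(A',B')}$ have the same marginal, where $(A,B)\ne(A',B')$. Then even spins lie in $A\cap A'$ and odd spins lie in $B\cap B'$ with probability $1-o(1)$. Bounding the entropy per site by the single-site entropies, we get
\[ P\le d\log\max W+\tfrac12\log\big(\lambda(A\cap A')\,\lambda(B\cap B')\big)+o(1). \]
On the other hand, the configurations that follow $(A,B)$ everywhere show that
\[ P\ge d\log\max W+\tfrac12\log\big(\lambda(A)\,\lambda(B)\big). \]
Since both patterns are dominant and they differ, $\lambda(A\cap A')\lambda(B\cap B')<\lambda(A)\lambda(B)$. This is a contradiction for large $d$, so Theorem~\ref{thm:finite} applies.

The hard-core model has $S=\{0,1\}$ and $W(s,s')=1-ss'$. It is primitive, and its dominant patterns are $(\{0,1\},\{0\})$ and $(\{0\},\{0,1\})$, which are equivalent. \qed

\end{document}
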